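\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4}
\numberwithin{equation}{section}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\A}{\mathfrak A}
\newcommand{\M}{\mathcal M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vc}{\operatorname{vec}}
\newcommand{\Rea}{\operatorname{Re}}

\begin{document}

\title{\bf The Modular Operator of the Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the Tomita--Takesaki modular operator of a half-infinite chain in the
ground state of the spin-$\frac12$ Heisenberg antiferromagnet. It is generated by the
lattice boost $\sum_j j\,\vec\sigma_j\cdot\vec\sigma_{j+1}$, and the algebra of the
half-chain is a factor of type $\mathrm{III}_1$. The proof compares two factorizations
of one operator, which represents a permutation of $2k$ spectral parameters and is a
product of elementary operators obeying the Coxeter relations.
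\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We prove that the ground state $\omega$ of the infinite antiferromagnetic chain
\be\label{H}
H=\frac14\sum_{j\in\mathbb Z}\vec\sigma_j\cdot\vec\sigma_{j+1}\,,
\ee
restricted to the sites $j\ge1$, is a thermal state at inverse temperature one for
\be\label{K}
K=\sum_{j\ge1}j\;\vec\sigma_j\cdot\vec\sigma_{j+1}\,.
\ee
Here $\omega$ is the limit of the ground states of rings of even length. Let
$\A_R$ and $\A_L$ be the $C^*$-algebras of the sites $j\ge1$ and $j\le0$. They act in the
GNS space of $\omega$, with ground state vector $\Omega$. Put $\M=\A_R''$, and let
$\alpha_t(X)=e^{itK}Xe^{-itK}$ be the dynamics of $\A_R$ generated by (\ref{K}).
The results are the following.

\begin{itemize}
\item[(A)] The restriction of $\omega$ to $\A_R$ is a KMS state of $\alpha$ at $\beta=1$. The vector
$\Omega$ is cyclic and separating for $\M$, and its modular operator acts as
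$\Delta^{it}X\Delta^{-it}=\alpha_{-t}(X)$ for $X\in\A_R$.
\item[(B)] Haag duality holds: $\A_L''=\M'$.
\item[(C)] $\Delta^{it}\to|\Omega\rangle\langle\Omega|$ weakly as $|t|\to\infty$, and $\M$ is a factor of type
$\mathrm{III}_1$.
\item[(D)] Energy and momentum obey $H\ge\frac\pi2\,|\sin p\,|$ on the whole GNS space.
\end{itemize}

The method shares its use of Coxeter relations with the construction of the R-operator for the modular double by
Chicherin and Derkachov~\cite{CD}. They attach an elementary operator to each
transposition of neighbouring spectral parameters. Two such operators are related by a
duality, and the Coxeter relations turn every permutation into a factorized operator.
In~\cite{CD} the group is $\mathfrak S_4$ and it acts on two pairs of parameters. We take $k$ pairs, the
group $\mathfrak S_{2k}$, and the elementary operators of Yang~\cite{Y}.

The parameters are equally spaced, and one permutation is written as two different words.
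After a duality transformation, the first word is a discretization of $e^{-K/2}$.
The second word contains a large piece of the isotropic square lattice, which produces
the ground state. The two expressions agree at every finite $k$, and (A) and (B) follow as
$k\to\infty$.

Statement (A) is the lattice form of the Bisognano--Wichmann theorem~\cite{BW}. It was
predicted from Baxter's corner transfer matrices~\cite{B}, see~\cite{Te,Th,PKL}, and
it is widely used as an ansatz for entanglement Hamiltonians~\cite{DEFV}. That derivation is
made for gapped chains, where a half-chain has a density matrix. For a gapless chain there
is no such matrix, and consequences of the formula have been postulated instead~\cite{JM}.

The type of $\M$ has been studied in~\cite{M,KMSW,LSW}. Matsui~\cite{M} excluded type I for
pure states of half-integer spin chains that are invariant under translations and rotations.
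Van Luijk, Stottmeister and Wilming~\cite{LSW} obtained type $\mathrm{III}_1$ for critical free fermions and
the spin chains dual to them. To our knowledge, neither (A) nor (C) has been proved before for an
interacting gapless chain. The curve in (D) was found from the Bethe ansatz by des Cloizeaux and
Pearson~\cite{dCP}. We obtain it as a lower bound for all states, with no assumption on Bethe roots.

The one deep result of statistical mechanics that we use is the continuity of the phase transition of the
random-cluster model at $q=4$~\cite{DST}. Rearranging a lattice by Yang--Baxter moves
goes back to Baxter~\cite{B2}, and it was applied to random-cluster measures in~\cite{DLM}.
We treat only the isotropic chain. We also do not claim that the sharply truncated Gibbs states of
(\ref{K}) converge to $\omega$. Our finite approximations are the states (\ref{rho}).

The last Section derives (C) and (D) from (A) and (B). The dynamics $\alpha$ is constructed in the Appendix.

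\section{Heisenberg chain and its ground state}

\subsection{Heisenberg chain}

Let $P_j$ interchange the spins at $j$ and $j+1$. Then $\vec\sigma_j\cdot\vec\sigma_{j+1}=2P_j-1$, and
inside commutators we may replace $K$ by $2\sum_j jP_j$. An operator is called local if it acts on
finitely many sites. The shift $j\to j+1$ is denoted by $\tau$.

On odd sites we use the basis $|\!\uparrow\rangle,|\!\downarrow\rangle$, and on even sites its image under
$\sigma^y$. In these bases
\be\label{e}
e_j\equiv1-P_j=|c\rangle\langle c|\,,\qquad |c\rangle=|11\rangle+|22\rangle\,.
\ee
Transposition $X^\top$ and complex conjugation $\bar X$ refer to these bases. For
$X\in\A_R$, let $X^r\in\A_L$ have the same matrix elements, with site $j$ replaced by site $1-j$.

A matrix $C$ on the sites $1,\dots,k$ defines a vector $\vc C=\sum_{a,b}C_{ab}\,|b\rangle^r\otimes|a\rangle$
on the sites $1-k,\dots,k$. We have $X^rY\vc C=\vc(YCX^\top)$. The mirror image of $\vc C$ is $\vc C^\top$.

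\subsection{Loop networks}\label{sec-loop}

We draw a Kronecker delta as a strand, so that $|c\rangle$ is an arc and a closed loop has the value $2$.
A {\it tile} has four legs and two states, the diagrams $1$ and $e$, each with a positive weight.
A {\it network} is a finite set of tiles on the sphere whose legs are joined by non-crossing strands.
It defines a probability measure on the states of its tiles, proportional to the product of the weights times
$2^{\#\text{loops}}$. Such representations of spin chains were introduced in~\cite{AN}; see also~\cite{ADW,R}.

Let an operator $X$ on $2n$ sites be inserted on $2n$ strands. Write $\langle X\rangle$ for the value of the network
with the insertion, divided by its value without it. Then
$$
\langle X\rangle=\mathbb E\,f_X\,,
$$
where $f_X$ is the same ratio for a single configuration. It depends only on the way the configuration pairs the
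$4n$ cut ends. In particular $f_X$ is bounded by a constant depending only on $X$.

A {\it block} of size $m$ is a square array of $2m\times2m$ tiles, such that the strands crossing its middle horizontal line are the
sites $1-m,\dots,m$. It is {\it isotropic} if the two states of each of its tiles have equal weights.
We claim that for every local $X$ there are a number $\omega(X)$ and a sequence $\eta_m\to0$ such that
\be\label{loc}
|\langle X\rangle-\omega(X)|\le\eta_m\quad\text{for every network with an isotropic block of size }m\,.
\ee

Indeed, fix the states of all tiles outside the block. They join the legs of the block by a non-crossing
pairing. Colour the faces of the array like a chessboard. The black faces are the vertices of a piece of the square
lattice, and each tile is an edge, open if its state connects the two black faces. By Euler's formula
$2^{\#\text{loops}}$ is proportional to $2^{\#\text{open edges}}\,4^{\#\text{clusters}}$. Here clusters are counted with the wiring
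induced by the exterior pairing. This is the critical random-cluster model with $q=4$. For any wiring it lies, in the sense of
stochastic order, between the free and the wired measures~\cite{G}.

The theorem of Duminil-Copin, Sidoravicius and Tassion~\cite{DST} says that the free and wired critical measures with $q=4$
have the same infinite-volume limit $\mu$, and that $\mu$ has no infinite cluster. So the probabilities of local events converge to their
$\mu$-values as $m\to\infty$, uniformly in the exterior.

A loop runs along an open cluster. Hence, for large $\ell$ and then large $m$, it is unlikely that a loop through the support of $X$ leaves
the central box of size $\ell$. Outside this event $f_X$ is determined by the tiles in that box. This proves (\ref{loc}) with
$\omega(X)=\mu(f_X)$.

If no loop meets the supports of both $X$ and $Y$, then $f_{XY}=f_Xf_Y$. The measure $\mu$ is mixing under
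translations~\cite[Ch.~4]{G}. Therefore
\be\label{clust}
\omega\big(X\,\tau^{2d}(Y)\big)\to\omega(X)\,\omega(Y)\,,\qquad d\to\infty\,.
\ee

\subsection{The ground state}

We check that $\omega$ is the limit of the ground states $\Omega_N$ of the rings of $2N$ sites.
The vector $\Omega_N$ is unique and has $S^z=0$~\cite{LM}. It is the positive Perron--Frobenius vector of $\sum_je_j$ in this sector.

Let $T$ be a closed row of $2N$ tiles with all weights equal to $1$. Up to a change of basis and a global spin flip, this is the six-vertex transfer
matrix with $a=b=1$, $c=2$. It is symmetric, preserves the sector $S^z=0$, and commutes with $\sum_je_j$~\cite{B,S}.
Thus $\Omega_N$ is an eigenvector of $T$.

The terms of $T$ include both cyclic shifts, and one of the shifts multiplied by any $e_j$. So $T^2\ge1+\sum_je_j$ entrywise, and $T^2$ is primitive in the sector.
It follows that $T^{2\ell}|c\rangle^{\otimes N}$, normalized, tends to $\Omega_N$ as $\ell\to\infty$.

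The expectation of $X$ in the vector $T^{2\ell}|c\rangle^{\otimes N}$ is given by a network. This network has an isotropic block of any size $m<\min(N,2\ell)$.
By (\ref{loc}), $\langle\Omega_N,X\Omega_N\rangle\to\omega(X)$.

Hence $\omega$ is a $\tau$-invariant ground state. Let $U=e^{ip}$ be the unitary operator with $UX\Omega=\tau(X)\Omega$.
By (\ref{clust}), the only $U$-invariant vectors are the multiples of $\Omega$.

\section{Elementary operators}

\subsection{Coxeter relations}

The building block is
\be\label{S}
\mathrm S_j(\theta)=1-\frac\theta\pi\,P_j=\Big(1-\frac\theta\pi\Big)+\frac\theta\pi\,e_j\,.
\ee
For $0<\theta<\pi$ it is both a positive definite matrix and a tile. Operators with $|i-j|>1$ commute, and multiplying out gives
\begin{gather}
\mathrm S_j(\theta)\,\mathrm S_j(-\theta)=1-\theta^2/\pi^2\,,\nonumber\\
\mathrm S_j(\theta)\,\mathrm S_{j+1}(\theta+\theta')\,\mathrm S_j(\theta')=
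\mathrm S_{j+1}(\theta')\,\mathrm S_j(\theta+\theta')\,\mathrm S_{j+1}(\theta)\,.\label{cox}
\end{gather}

Attach real parameters $\mathbf u=(u_{1-k},\dots,u_k)$ to the sites, with all $|u_i-u_j|<\pi$. To the transposition
$s_j$ of $u_j$ and $u_{j+1}$ we assign the operator $\mathrm S_j(u_j-u_{j+1})$. To a word in the $s_j$ we assign the product of these
operators, each evaluated on the current sequence of parameters. The relations above are the defining relations of
$\mathfrak S_{2k}$. So, as in~\cite{CD}, the product depends only on the permutation, here up to a positive factor.

Let $\mathbf u$ be a rearrangement of
$$
\mathbf a=(a_1,a_1,a_2,a_2,\dots,a_k,a_k)\,,\qquad a_1>a_2>\dots>a_k\,.
$$
Choose a word taking $\mathbf a$ to $\mathbf u$, and apply its operator to $|c\rangle^{\otimes k}$. Call the result $\Psi(\mathbf u)$.
The stabilizer of $\mathbf a$ is generated by transpositions of equal neighbours, and $\mathrm S_j(0)=1$. Therefore
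{\it $\Psi(\mathbf u)$ does not depend on the word, up to a positive factor}.

A step is called {\it positive} if $u_j>u_{j+1}$ before the step. A word made of positive steps represents $\Psi(\mathbf u)$ by a planar diagram of tiles.

\subsection{Duality transformation}

A quarter turn interchanges the diagrams $1$ and $e$. By (\ref{S}) it takes $\mathrm S(\theta)$ to $\mathrm S(\pi-\theta)$.

To keep track of this, draw a tile as a rhombus with a leg at the midpoint of each side, and use the following rule.
{\it The state whose arcs cut off the two corners of angle $\theta$ has weight $1-\theta/\pi$.}
The rule does not involve the orientation of the rhombus. Take two adjacent sides as the input and the other two as the output. The rhombus is then the
operator $\mathrm S(\theta)$, where $\theta$ is the angle at the corners in which input meets output. So a
tiling by rhombi can be read as a product of operators (\ref{S}) in any direction.

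\section{The corner operator}

Let $k$ be odd and $\varepsilon=\pi/k$. On the sites $1,\dots,k$ we define
\be\label{C}
O=\prod_{j\ \rm odd}\mathrm S_j(j\varepsilon)\,,\qquad E=\prod_{j\ \rm even}\mathrm S_j(j\varepsilon)\,,\qquad C=(OE)^k\,,
\ee
where $1\le j\le k-1$. Since $\mathrm S_j(j\varepsilon)=1-\frac jkP_j$, near the first site $C$ is a Trotter approximation to $e^{-K/2}$.
The aim of this Section is the formula
\be\label{main}
\lim_{k\to\infty}\frac{\tr\big(C\,Y\,C\,X^\top\big)}{\tr C^2}=\omega(X^rY)
\ee
for local $X,Y\in\A_R$. Put
$$
(b_1,b_2,b_3,b_4,b_5,\dots)=(0,\varepsilon,-\varepsilon,2\varepsilon,-2\varepsilon,\dots)\,,\qquad
\mathbf u=(b_k,\dots,b_1,b_1,\dots,b_k)\,.
$$
The numbers $b_1,\dots,b_k$ are the $k$ multiples of $\varepsilon$ in $(-\frac\pi2,\frac\pi2)$. We factorize $\Psi(\mathbf u)$ in two ways.

\subsection{The first factorization}

We show that, for a suitable word,
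\be\label{first}
\Psi(\mathbf u)=\vc C\,.
\ee
Consider the points
$$
v_{j,\varphi}=\frac{\sin(j\varepsilon/2)}{\sin(\varepsilon/2)}\;e^{i\varphi}\,,\qquad 0\le j\le k\,,\qquad
\varphi\in\tfrac{j-1}2\,\varepsilon+\varepsilon\mathbb Z\,.
$$
Each is the sum of $j$ consecutive unit vectors $e^{in\varepsilon}$, centred at the angle $\varphi$. Therefore, for $1\le j\le k-1$ and
$\varphi\in\frac j2\varepsilon+\varepsilon\mathbb Z$, the points
$$
v_{j-1,\varphi}\,,\quad v_{j,\varphi-\varepsilon/2}\,,\quad v_{j+1,\varphi}\,,\quad v_{j,\varphi+\varepsilon/2}
$$
form a unit rhombus $Q_{j,\varphi}$. Its angle at the inner and outer corners is $j\varepsilon$.

These rhombi form the classical rosette tiling of the regular $2k$-gon with side $2$. Indeed, take a sector between two consecutive rays
$\varphi\in\frac\varepsilon2\mathbb Z$. The points $v_{j,\varphi}$ alternate between the two rays and their radii increase with $j$. They cut the part of the polygon in this sector
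into triangles, which are the halves of the rhombi. The points with $j=k$ are the corners of the polygon, and those with $j=k-1$ are the midpoints of its sides.

The {\it right cut} is the path through $v_{j,0}$ ($j$ odd) and $v_{j,\varepsilon/2}$ ($j$ even). Its edges have the directions $b_1,\dots,b_k$.
The {\it left cut} is its rotation by $\pi$. Together they form a path from the leftmost to the rightmost corner, with the sequence of directions $\mathbf u$.
We label its edges by the sites $1-k,\dots,k$.

Above this path lie the rhombi $Q_{j,\varphi}$ with $0<\varphi\le\pi$. We regard them as tiles. On each of the $k$ upper sides of the polygon we join the two unit edges by an
arc $|c\rangle$. The result is a vector on the sites $1-k,\dots,k$, which we compute twice.

First read the diagram clockwise, from the left cut to the right cut. An edge between the levels $j-1$ and $j$ carries the site $j$. The rhombus $Q_{j,\varphi}$ is the
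operator $\mathrm S_j(j\varepsilon)$. The rhombi with $\varphi=\pi$ give $E$, those with $\varphi=\pi-\varepsilon/2$ give $O$, and so on, down to $O$ at $\varphi=\varepsilon/2$.
The boundary arcs carry the site $k$ unchanged from one rhombus to the next. So the vector is $\vc\,(OE)^k$.

Now read the same diagram downwards. No edge is vertical. From left to right the upper boundary has the directions $\mathbf a$, where
$a_1>\dots>a_k$ are the numbers $b_j$ in decreasing order. It carries the vector $|c\rangle^{\otimes k}$.

This path can be lowered to the two cuts one rhombus at a time, as usual for rhombus tilings~\cite{E}. To see this, consider the edges of the current path that are
upper sides of remaining rhombi. A maximal run of such edges begins with an upper left side and ends with an upper right side. So somewhere an upper left side is
followed by an upper right side. Both rhombi contain the points just below the common vertex, so they coincide, and this rhombus can be removed.

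Removing it interchanges two neighbouring directions $u_j>u_{j+1}$. Its left and right corners have the angle $u_j-u_{j+1}$, so it contributes
$\mathrm S_j(u_j-u_{j+1})$. Thus the vector is $\Psi(\mathbf u)$, and (\ref{first}) is proved.

\subsection{The second factorization}

Fix $m$ and let $k>4m$. The $m$ largest entries of the right half of $\mathbf u$ stand at sites $j>m$, and they equal $\frac\pi2+O(m/k)$.
The entries at the central sites $1-m,\dots,m$ are $O(m/k)$. We sort $\mathbf u$ in three stages.

\begin{enumerate}
\item Move these $m$ largest entries to the left, keeping their order, to the sites $m+1,\dots,2m$.
\item Move them further to the left, across the $2m$ central entries.
\item Finish the sorting by interchanging neighbours that stand in increasing order.
\end{enumerate}

Every step moves a larger entry to the left of a smaller one. So the reversed word consists of positive steps, and
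\be\label{second}
\Psi(\mathbf u)\propto W_1\,B\,W_3\,|c\rangle^{\otimes k}\,.
\ee
Here $W_1$, $B$, $W_3$ are products of tiles coming from the three stages. The factor $W_1$ acts only on the sites $j>m$. The factor $B$ is a rectangular array of
$m\times2m$ tiles with angles $\frac\pi2+O(m/k)$. The legs on one of its long sides are the central sites.

By (\ref{first}), the ratio in (\ref{main}) equals
$$
\frac{\langle\vc C^\top,\;X^rY\,\vc C\rangle}{\langle\vc C^\top,\;\vc C\rangle}\,,
$$
where $\vc C$ is proportional to (\ref{second}) and $\vc C^\top$ to its mirror image. This is the expectation $\langle X^rY\rangle$ in a network.
The array $B$ and its mirror copy are glued along the central sites, and they form a block of size $m$.

The weights in this block are $\frac12+O(m/k)$. Replacing them by $\frac12$ changes all probabilities by a factor $1+O(m^3/k)$.
We apply (\ref{loc}), let $k\to\infty$ and then $m\to\infty$. This gives (\ref{main}).

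\section{The modular operator}

The operator $OE$ is similar to the positive definite operator $A=O^{1/2}EO^{1/2}$. Define
\be\label{rho}
\rho_k=\frac{A^{2k}}{\tr A^{2k}}\,,\qquad G^{(k)}_{X,Y}(z)=\tr\big(\rho_k^{1-z}\,X\,\rho_k^{\,z}\,Y\big)\,.
\ee
These functions are entire. H\"older's inequality for Schatten norms gives
\be\label{bound}
|G^{(k)}_{X,Y}(z)|\le\|X\|\,\|Y\|\,,\qquad 0\le\Rea z\le1\,.
\ee

Conjugation of a fixed local $Y$ by $O^{1/2}$ or by $A$ involves a bounded number of factors $1-\frac jkP_j$. With $h=\frac1{2k}$ we thus have, in norm,
\be\label{AY}
O^{-1/2}\,Y\,O^{1/2}=Y+O(h)\,,\qquad AYA^{-1}=Y-h\,[K,Y]+O(h^2)\,.
\ee
Since $C=O^{1/2}A^kO^{-1/2}$, the first relation together with (\ref{main}) and (\ref{bound}) gives
\be\label{half}
G^{(k)}_{X^\top,Y}(\tfrac12)\to\omega(X^rY)\,.
\ee
The case $X=1$ shows that $\tr\rho_kY\to\omega(Y)$. Hence
\be\label{ends}
G^{(k)}_{X,Y}(0)\to\omega(XY)\,,\qquad G^{(k)}_{X,Y}(1)\to\omega(YX)\,.
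\ee
Further, $\rho_k^h$ is proportional to $A$. So the second relation in (\ref{AY}) gives, uniformly for $0\le\Rea z\le1$,
\be\label{step}
G^{(k)}_{X,Y}(z+h)=G^{(k)}_{X,AYA^{-1}}(z)=G^{(k)}_{X,Y}(z)-h\,G^{(k)}_{X,[K,Y]}(z)+O(h^2)\,.
\ee

By Montel's theorem and a diagonal argument, choose a subsequence along which $G^{(k)}_{X,Y}\to G_{X,Y}$ in the open strip for all local $X,Y$.
Let $\delta$ be the generator of $\alpha$, so that $\delta Y=i[K,Y]$ for local $Y$. From (\ref{step}),
\be\label{ode}
G'_{X,Y}(z)=i\,G_{X,\delta Y}(z)\,.
\ee
The right hand side is bounded, so $G_{X,Y}$ extends continuously to the closed strip.

Summing (\ref{step}) along the real segment and using (\ref{ends}), we find $G_{X,Y}(x)=\omega(XY)+O(x)$ and $G_{X,Y}(1-x)=\omega(YX)+O(x)$ for $0<x<1$. Therefore
\be\label{values}
G_{X,Y}(0)=\omega(XY)\,,\qquad G_{X,Y}(1)=\omega(YX)\,,\qquad G_{X^\top,Y}(\tfrac12)=\omega(X^rY)\,.
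\ee

By (\ref{bound}) the definition of $G_{X,Y}$ and the values (\ref{values}) extend to all $X,Y\in\A_R$. Local operators form a core for $\delta$ (see the Appendix), so (\ref{ode})
holds for all $Y$ in the domain of $\delta$. For such $Y$ the derivative of $G_{X,\alpha_tY}(z+it)$ in $t$ vanishes. By continuity
$G_{X,Y}(z+it)=G_{X,\alpha_{-t}Y}(z)$ for all $X,Y$ and all $z$ in the closed strip. In particular
\be\label{kms}
G_{X,Y}(it)=\omega\big(X\,\alpha_{-t}(Y)\big)\,,\qquad G_{X,Y}(1+it)=\omega\big(\alpha_{-t}(Y)\,X\big)\,.
\ee
This is the KMS condition at $\beta=1$.

Let $\xi$ be the GNS vector of the restriction of $\omega$ to $\A_R$. For a KMS state at $\beta=1$ this vector is separating for $\A_R''$, and its modular operator obeys
$\Delta^{it}X\Delta^{-it}=\alpha_{-t}(X)$~\cite[Sect.~5.3.1]{BR}. Let $J$ be the modular conjugation.

The function $\langle X^*\xi,\Delta^zY\xi\rangle$ is continuous for $0\le\Rea z\le\frac12$ and analytic inside. By (\ref{kms}) it agrees with $G_{X,Y}$ on the imaginary axis, and so also at $z=\frac12$.
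With (\ref{values}) and $\Delta^{1/2}Y\xi=JY^*\xi$ we obtain
\be\label{pur}
\omega(X^rY)=\langle\bar X\xi,\;\Delta^{1/2}Y\xi\rang=\langle\xi,\;Y\,J\bar XJ\,\xi\rangle\,.
\ee

The map $X^r\mapsto J\bar XJ$ is a representation of $\A_L$ commuting with $\A_R$. By (\ref{pur}), the resulting representation of the whole chain is the GNS
representation of $\omega$, with $\Omega=\xi$. This proves (A). Tomita's theorem gives $\A_L''=J\M J=\M'$, which is (B).

\section{Consequences for the ground state}

\subsection{Type of the half-chain algebra}

Let $\alpha'$ be the dynamics of $\A_R$ generated by $K'=2\sum_j(j-1)P_j$. It fixes the first site and satisfies $\alpha'_t\tau=\tau\alpha_t$. Denote its generator by $\delta'$.

For real $t$ the operator $\mathrm S_j\equiv\mathrm S_j(2\pi it)=1-2itP_j$ is a multiple of a unitary. For $Y$ on the sites $1,\dots,n$ put
$$
\lambda_t(Y)=\Lambda\,Y\Lambda^{-1}\,,\qquad \Lambda=\mathrm S_1\mathrm S_2\cdots\mathrm S_N\,,\qquad N\ge n\,.
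$$
This does not depend on $N$, and it defines an isometric endomorphism of $\A_R$. We claim that
\be\label{ladder}
\alpha'_t\,\alpha_{-t}=\lambda_t\,.
\ee
This is a half-line form of Tetel'man's relation between the boost and the transfer matrix~\cite{Te}.

Indeed, differentiate (\ref{cox}) at $\theta'=0$. With a dot for $d/dt$, the result is
$$
2i\,\big(P_{j+1}\,\mathrm S_j\mathrm S_{j+1}-\mathrm S_j\mathrm S_{j+1}\,P_j\big)=\dot{\mathrm S}_j\,\mathrm S_{j+1}-\mathrm S_j\,\dot{\mathrm S}_{j+1}\,.
$$
Insert this into $\Lambda$, multiply by $j$ and sum:
$$
2i\sum_{j=1}^{N-1}j\,\big(P_{j+1}\Lambda-\Lambda P_j\big)=\dot\Lambda-N\,\Lambda\,\mathrm S_N^{-1}\dot{\mathrm S}_N\,.
$$
For $N\ge n+2$ the operator $\mathrm S_N^{-1}\dot{\mathrm S}_N$ commutes with $Y$. Hence $\dot\lambda_t(Y)=\delta'\lambda_t(Y)-\lambda_t(\delta Y)$ for local $Y$.
For $\nu_t=\alpha'_{-t}\lambda_t$ this says
$$
\nu_t(Y)=Y-\int_0^t\nu_s(\delta Y)\,ds\,.
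$$
By the core property the last identity holds on the whole domain of $\delta$. Then $\nu_t\alpha_t$ is constant in $t$, which is (\ref{ladder}).

As $|t|\to\infty$, the operator $\mathrm S_j/(-2it)$ tends to $P_j$. Also $P_1\cdots P_n\,Y\,P_n\cdots P_1=\tau(Y)$. Thus for local $Y$
\be\label{contr}
\|\tau\alpha_t(Y)-\alpha_t(Y)\|=\|\tau(Y)-\alpha'_{-t}\alpha_t(Y)\|=\|\tau(Y)-\lambda_{-t}(Y)\|\to0\,.
\ee

The rest follows the argument used for wedge algebras in field theory~\cite{D,L}. By (A) and (\ref{contr}), $(U-1)\Delta^{-it}Y\Omega\to0$.
Every weak limit point of $\Delta^{-it}Y\Omega$ is therefore $U$-invariant, and so it equals $\omega(Y)\Omega$. The vectors $Y\Omega$ with local $Y\in\A_R$ are dense, so
$\Delta^{it}\to|\Omega\rangle\langle\Omega|$ weakly.

If $x\in\M$ is fixed by the modular group, then $x\Omega$ is a multiple of $\Omega$. Since $\Omega$ is separating, $x$ is a scalar. A von Neumann algebra other than $\mathbb C$ that has a faithful
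normal state with trivial centralizer is a factor of type $\mathrm{III}_1$~\cite{L}. This proves (C). Together with (B), it also shows that $\omega$ is pure.

By~\cite{LSWW}, every unit vector is {\it embezzling} for a pair $\M,\M'$ when $\M$ is a type $\mathrm{III}_1$ factor in standard form. So (A)--(C) give the following property of the
Heisenberg ground state. For any unit vector $\chi\in\mathbb C^n\otimes\mathbb C^n$ and any $\eta>0$, there are unitaries $w$ and $w'$ with
$$
\big\|\,ww'\,\big(\Omega\otimes|11\rangle\big)-\Omega\otimes\chi\,\big\|<\eta\,,
$$
where each of $w,w'$ acts on one half-chain and one copy of $\mathbb C^n$.

\subsection{Energy and momentum}

In the GNS space the Hamiltonian is defined by $HX\Omega=[H,X]\Omega$ for local $X$. It is nonnegative and commutes with $U$, and the local vectors $X\Omega$ form a core for it~\cite[Ch.~6]{BR}.

By (\ref{pur}), $J$ implements the reflection $j\to1-j$ combined with time reversal. So $J$ preserves local vectors, commutes with $H$, and satisfies $JUJ=U^{-1}$.
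The same formula and (A) show that, for $X$ local on the whole chain,
$$
-\log\Delta\;X\Omega=\Big[\sum_{j\in\mathbb Z}j\,\vec\sigma_j\cdot\vec\sigma_{j+1},\,X\Big]\,\Omega\,.
$$
The algebra $U\M U^{-1}\subset\M$ has the modular objects $\Delta_1=U\Delta U^{-1}$ and $J_1=UJU^{-1}$. On local vectors $\log\Delta_1-\log\Delta=4H$.

We use the following theorem on inclusions of von Neumann algebras with a common cyclic and separating vector~\cite{Bo,AZ}. The function $V(it)=\Delta^{it}\Delta_1^{-it}$ has a strongly continuous
extension $V(z)$ to $0\le\Rea z\le\frac12$. It is analytic inside, and
$$
\|V(z)\|\le1\,,\qquad V(\tfrac12-\bar z)=J\,V(z)\,J_1\,.
$$
In our case $V(0)=1$ and $V(\frac12)=JJ_1=U^{-2}$.

For a local vector $\chi$ put $g(z)=\langle\chi,(1-V(z))\chi\rangle/z$. This function is bounded on the imaginary axis, and along it $g(z)\to4\langle\chi,H\chi\rangle$ as $z\to0$.
Inside the strip $g(z)=O(1/|z|)$. By the Phragm\'en--Lindel\"of principle $g$ is bounded, so it has the same limit along the real axis.
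Since $\|\chi\|^2-\|V\chi\|^2\le2\Rea\langle\chi,(1-V)\chi\rangle$, we get
\be\label{julia}
\limsup_{x\downarrow0}\ \frac{\|\chi\|^2-\|V(x)\chi\|^2}{\sin2\pi x}\le\frac4\pi\,\langle\chi,H\chi\rangle\,.
\ee
The same bound holds with $V(\frac12-x)$ in place of $V(x)$, because $\|V(\frac12-x)\chi\|=\|V(x)J_1\chi\|$.

The map $z\mapsto\tan\pi(z-\frac14)$ takes the strip to the unit disc. So Pick's theorem says that the kernel
$$
\frac{1-V(w)^*\,V(z)}{\sin\pi(z+\bar w)}
$$
is positive semidefinite. We apply the Cauchy--Schwarz inequality for this kernel to the vector $\chi$ at $z=x$ and the vector $U\chi$ at $w=\frac12-x$. Letting $x\to0$ and using (\ref{julia}), we obtain
$$
2\,|\langle\chi,\sin p\;\chi\rangle|=|\langle U\chi,(1-U^2)\chi\rangle|\le\frac4\pi\,\langle\chi,H\chi\rangle\,.
$$
Thus $H\ge\pm\frac\pi2\sin p$ on a core. Since $H$ and $p$ commute, this is (D).

\appendix
\section{The boost dynamics}

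The couplings in (\ref{K}) are unbounded, so we give the construction of $\alpha$. Let $\alpha^N$ be generated by $K_N=2\sum_{j<N}jP_j$, and let $X$ act on the sites $1,\dots,n$.
We follow Lieb and Robinson~\cite{LR}. Let $c_j(t)$ be the supremum of $\|[B,\alpha^N_s(X)]\|$ over $|s|\le t$ and over operators $B$ of norm at most one acting on sites $\ge j$.

Fix $n<j\le N$. Let $\tilde\alpha$ be generated by $K_N-v$, where $v=2(j-1)P_{j-1}$. It preserves the algebra of the sites $\ge j$.
Put $B_s=\alpha^N_{-s}\tilde\alpha_s(B)$ and $F(s)=[B_s,X]$. Then $F(0)=0$, and the Jacobi identity gives
$$
F'(s)=-i\,\big[\alpha^N_{-s}(v),F(s)\big]-i\,\big[[\alpha^N_{-s}(v),X],B_s\big]\,.
$$
The first term preserves the norm, so $c_j(t)\le4(j-1)\int_0^tc_{j-1}(s)\,ds$. Starting from $c_n\le2\|X\|$ we obtain
\be\label{LRb}
\big\|[P_N,\alpha^N_t(X)]\big\|\le2\,\|X\|\binom{N-1}{n-1}(4|t|)^{N-n}\,.
\ee

For $|t|\le\frac18$ this is exponentially small in $N$. By Duhamel's formula, $\alpha_t^N(X)$ then converges in norm, uniformly in $|t|\le\frac18$. The maps $\alpha_t^N$ are isometric groups, so the convergence extends to all
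$X\in\A_R$ and all $t$. The limit $\alpha$ is a strongly continuous group of automorphisms. Its generator $\delta$ extends the derivation $\delta_0=i[K,\cdot\,]$ defined on local operators.

Finally, for local $X$, large $N$ and $|t|\le\frac18$, the bound (\ref{LRb}) gives
$$
\delta_0\,\alpha^N_t(X)=\alpha^N_t(\delta_0X)+2iN\,[P_N,\alpha^N_t(X)]\ \to\ \alpha_t(\delta_0X)\,.
$$
So $\alpha_t$ maps local operators into the domain of the closure $\bar\delta_0$, and commutes with $\bar\delta_0$ on them. Taking closures and iterating, we see that this domain is invariant under all $\alpha_t$.
A dense invariant subspace of the domain of a generator is a core~\cite[Sect.~3.1]{BR}. Hence $\bar\delta_0=\delta$, and local operators form a core for $\delta$.

\end{document}
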